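# Binary forms of bounded discriminant belonging to a given field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a number field of degree $n\ge3$. We count the $\mathrm{GL}_2(\mathbb Z)$-classes of integral binary forms of degree $n$ which have a root generating $K$ and discriminant at most $X$ in absolute value. Their number is shown to be $c_KX^{1/(n-1)}$, with an explicit constant $c_K>0$ and a power saving in the error term. For $n=3$ the asymptotic formula follows from work of Datskovsky and Wright.

We also sharpen Evertse's theorem that every such class contains a form of height $O(|D|^{21/(n-1)})$, where $D$ is the discriminant. The constant 21 is replaced by a quantity which tends to 2 as $n\to\infty$, and 2 is best possible.

## Introduction

Fix a number field $K$ of degree $n\ge3$. A binary form $F\in\mathbb Z[x,y]$ of degree $n$ is said to *belong to* $K$ if $F(x,1)$ has a root which generates $K$. The forms $\pm F\circ U$ with $U\in\mathrm{GL}_2(\mathbb Z)$ are called *equivalent* to $F$, and they all have the same discriminant $D(F)$. Our subject is the number $N_K(X)$ of equivalence classes of forms which belong to $K$ and satisfy
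$$|D(F)|\le X.\tag1$$

The case $n=3$ is well understood. Davenport [D2] counted the classes of all irreducible cubic forms satisfying (1). Those belonging to $K$ correspond to the isomorphism classes of orders of $K$, and the Dirichlet series counting orders was found by Datskovsky and Wright [DW]. It shows that $N_K(X)$ is asymptotic to a constant times $X^{1/2}$.

Much less is known when $n\ge4$. Birch and Merriman [BM] proved that the number of classes of given degree and nonzero discriminant is finite, and Evertse and Győry [EG] made this effective. Bérczes, Evertse and Győry [BEG] bounded the number of classes with given field and discriminant. Summing their bound gives $N_K(X)=O(X^{1/2+\varepsilon})$. In another direction, write $H(F)$ for the largest absolute value of a coefficient of $F$. Evertse [E1] showed that each $F$ belonging to $K$ is equivalent to a form $F^*$ with
$$H(F^*)\le C(K)|D(F)|^{21/(n-1)}.\tag2$$
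By Schanuel's theorem [Sc] there are about $H^2$ forms of height at most $H$ belonging to $K$, so (2) gives $N_K(X)=O(X^{42/(n-1)})$. The true order of magnitude does not appear to have been determined in any degree above 3.

A typical form of height $H$ has discriminant about $H^{2n-2}$, which suggests the order $X^{1/(n-1)}$. But for $n\ge4$ the roots can gather in clusters which no change of variables will disperse, and the discriminant is then small compared with every height in the class. This raises three questions. Are such forms rare enough for the prediction to hold? How large can the least height in a class be? How tightly can the roots cluster? We take these in turn. Unless otherwise indicated, implied constants depend only on $K$ and on $\varepsilon$, an arbitrary positive number.

Let $z\mapsto z_i$ $(1\le i\le n)$ be the embeddings of $K$ into $\mathbb C$, and let $\bar\imath$ be the index of the embedding complex conjugate to the $i$th. We regard $K$ as a subset of
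$$K_{\mathbb R}=\{\mathbf z\in\mathbb C^n: z_{\bar\imath}=\overline{z_i}\ \text{ for all } i\},$$
which carries the Euclidean measure induced from $\mathbb C^n$. Let $\mathrm{PGL}_2(\mathbb R)$ act on each coordinate by Möbius transformations, and put
$$V=\int_{\mathrm{PGL}_2(\mathbb Z)\backslash K_{\mathbb R}}\ \prod_{i<j}|z_i-z_j|^{-2/(n-1)}\,d\mathbf z .$$
The measure being integrated is invariant, and $V$ depends only on the signature of $K$. Write $D_K$ for the discriminant of $K$ and $\rho_K$ for the residue of $\zeta_K$ at 1.

**Theorem 1.** *For every number field $K$ of degree $n\ge3$ the integral $V$ is finite, and there is an $\eta>0$ such that*
$$N_K(X)=c_KX^{1/(n-1)}+O\big(X^{1/(n-1)-\eta}\big),\qquad c_K=\frac{\zeta(2)\,\rho_K\,V}{2\,\zeta_K(2)\,|D_K|^{1/2}\,|\mathrm{Aut}\,K|}.$$
*If $K$ is totally real, then $V=\zeta(2)(n-2)(2\pi)^{n-2}\,\Gamma\big(\frac{n-2}{n-1}\big)^{1-n}$.*

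The orders $\mathbb Z[z]\cap\mathbb Z[z^{-1}]$ with $\mathbb Q(z)=K$ are called rationally monogenic. They are the invariant orders of the primitive forms belonging to $K$, and have the same discriminants as those forms. Each comes from a bounded number of classes [BEG], so the number of them with discriminant at most $X$ in absolute value has order $X^{1/(n-1)}$. If $n\ge5$ and the Galois group is 5-transitive, all but finitely many come from a single class [E3]. Their number is then asymptotic to $\zeta(2)^{-1}c_KX^{1/(n-1)}$.

**Theorem 2.** *For $n\ge4$ there are numbers $e_n$, depending only on $n$, with*
$$e_n\le 9-\frac{24}n,\qquad e_n=2+O\big((\log n)^{-1/2}\big)\quad(n\to\infty),$$
*such that every form $F$ belonging to $K$ is equivalent to a form $F^*$ with*
$$H(F^*)\ll|D(F)|^{e_n/(n-1)+\varepsilon}.$$
*If $K$ has at most one real embedding, no exponent below $2/(n+3)$ is admissible here.*

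For the third question, let $q(\kappa)$ be the number which a standard normal variable exceeds with probability $\kappa$, and set
$$\psi(\kappa)=\int_0^\kappa q(u)\,du=\frac{e^{-q(\kappa)^2/2}}{\sqrt{2\pi}},\qquad \gamma_k=k-\frac{\psi(k/n)}{\psi(1/n)}.$$

**Theorem 3.** *Let $\mathcal T$ be a family of subsets of $\{1,\dots,n\}$ with at least two elements each, any two of which are nested or disjoint. Let $\ell_C\ge0$ for $C\in\mathcal T$. Suppose $F$ belongs to $K$ and has a root $z\in K$ with*
$$|z_i-z_j|\le\exp\Big(-\sum_{C\ni i,j}\ell_C\Big)$$
*whenever $i$ and $j$ lie in a common member of $\mathcal T$. Then*
$$\sum_{C\in\mathcal T}\gamma_{|C|}\,\ell_C\le(2+\varepsilon)\log H(F)+O(1).$$

The inequality $|D(F)|\ge1$ gives this with $k(k-1)/(n-1)$ in place of $\gamma_k$, whereas $\gamma_k\sim k\log k/(2\log n)$ for fixed $k$ as $n\to\infty$. Earlier improvements on the discriminant inequality in a fixed field are due to Evertse [E2]. As in Roth's theorem, the implied constants in our three theorems are ineffective. In particular, we obtain no count of all forms of degree $n$.

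Section 1 sets up the description of clusters by trees and states the proposition on which Theorem 1 rests. Section 2 chooses convenient representatives. Section 3 contains the Diophantine approximation, and Section 4 a first counting argument. Together these suffice for $n\ge12$. Smaller degrees need a second counting argument, given in Section 5. The proposition is proved in Section 6, the main term is computed in Section 7, and the theorems are deduced in Section 8.

## 1. Definitions and a numerical lemma

A *generator* is a $z\in K$ with $\mathbb Q(z)=K$. Let $a(z)$ be the norm of its denominator ideal. Then $F_z=a(z)\prod_i(x-z_iy)$ is the primitive form with root $z$, and we put $D(z)=D(F_z)$. An orbit of generators under $\mathrm{GL}_2(\mathbb Z)$ is a *class*, and an orbit under $\mathrm{GL}_2(\mathbb Q)$ is a *rational class*. The normal closure of $K$ is denoted by $\tilde K$.

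Let $G$ be the group of real $2\times2$ matrices of determinant $\pm1$. For $g\in G$ put
$$\mathcal H_g(z)=a(z)\prod_{i=1}^n\|g(z_i,1)^{tr}\|,\qquad P_g(z)=\mathcal H_g(z)^{2/n}.$$
Thus $\mathcal H_g(z)$ is the height of $F_z\circ g^{-1}$ in the sense of [T]. We have $\mathcal H_1(z)\asymp H(F_z)$, and $\mathcal H_g(Uz)=\mathcal H_{gU}(z)$ for $U\in\mathrm{GL}_2(\mathbb Z)$.

Write
$$\delta(\xi,\xi')=\frac{|\xi-\xi'|}{(1+|\xi|^2)^{1/2}(1+|\xi'|^2)^{1/2}}\le1$$
for the chordal distance. Then
$$|D(z)|=\mathcal H_g(z)^{2n-2}\prod_{i<j}\delta(gz_i,gz_j)^2,\tag3$$
so that $P_g(z)\ge1$. For distinct generators $z,z'$ we have
$$\mathcal H_g(z)\mathcal H_g(z')\prod_i\delta(gz_i,gz_i')=a(z)a(z')\prod_i|z_i-z_i'|\ge1.\tag4$$

We will often write $z_i=\alpha_i/\beta_i$ with coprime algebraic integers $\alpha_i,\beta_i$, and put $\mathbf v_i=(\alpha_i,\beta_i)^{tr}$. Here $\beta_i$ generates the denominator ideal of $z_i$. Hence $\beta_1\cdots\beta_n$ is $a(z)$ times a unit, and for each $i$
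$$\operatorname{mean}_\phi\ \log\|g\,\phi(\mathbf v_i)\|=\tfrac12\log P_g(z),\tag5$$
where $\phi$ runs through the automorphisms of a sufficiently large Galois number field.

Every element of $G$ is an orthogonal matrix times
$$g_w=y^{-1/2}\begin{pmatrix}1&-x\\0&y\end{pmatrix}$$
for some $w=x+y\sqrt{-1}$ in the upper half plane. If $\mathbf z\in K_{\mathbb R}$ has distinct coordinates, then $\prod_i\|g_w(z_i,1)^{tr}\|$ attains its minimum at a unique point $w=w(\mathbf z)$. This is Julia's covariant; see [SC]. The map $\mathbf z\mapsto w(\mathbf z)$ is semialgebraic, symmetric in the coordinates and $G$-equivariant. Let
$$\mathcal D=\{w:0\le x\le\tfrac12,\ |w|\ge1\},\qquad \mathcal F=\{\mathbf z:w(\mathbf z)\in\mathcal D\}.$$
Both are fundamental domains for $\mathrm{PGL}_2(\mathbb Z)$, up to sets of measure zero.

A *tree* $\ell$ assigns a number $\ell_C\ge0$ to each $C\subseteq\{1,\dots,n\}$ with $|C|\ge2$, in such a way that any two sets in its support are nested or disjoint. It is *balanced* if $\ell_{\bar C}=\ell_C$ for all $C$ and $\ell_C=0$ for $|C|>n/2$. We put
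$$u_{ij}=\sum_{C\ni i,j}\ell_C,\qquad L(\ell)=\sum_C\ell_C,$$
$$\sigma_k(\ell)=\frac{k(k-1)}{n(n-1)}\sum_{|C|=k}\ell_C,\qquad \sigma(\ell)=\sum_k\sigma_k(\ell).$$
Thus $\sigma(\ell)$ is the mean of the $u_{ij}$.

We say that $(z,g)$ *has type* $\ell$ if
$$|\log\delta(gz_i,gz_j)+u_{ij}|\le c_0\qquad(i\ne j),$$
where $c_0\ge0$ depends only on $n$ and is fixed in Lemma 2. In that case (3) gives
$$1\le|D(z)|^{1/(n(n-1))}\asymp P_g(z)e^{-\sigma(\ell)}.\tag6$$
For $P\ge1$, let $\mathcal S(P,\ell)$ be the set of generators $z$ such that $(z,g)$ has type $\ell$ for some $g$ with $P_g(z)\le P$. This is a union of classes, and $N(P,\ell)$ denotes their number.

**Proposition.** *For each $\beta>0$ there is an $\eta>0$ such that*
$$N(P,\ell)\ll_\beta P^{n-\eta}e^{-n\sigma(\ell)}$$
*for all $P\ge2$ and all balanced trees $\ell$ with $L(\ell)\ge\beta\log P$.*

By (6), this saves a power of $P$ over the main term of Theorem 1. The proof is in Section 6. It will use the following facts about the $\gamma_k$.

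**Lemma 1.** *Put $r(\kappa)=\psi(\kappa)/\kappa$. For $2\le k\le n/2$ we have*
$$\gamma_k\ge\frac{2k(k-1)}{n-2}\Big(1-\frac{r(1/2)}{r(1/n)}\Big).$$
*If also $n\ge12$, then $\gamma_k>k^2/(n-1)$.*

*Proof.* The function $q$ is decreasing and convex on $(0,1/2]$, and hence so is $r(\kappa)=\int_0^1q(\kappa u)\,du$. Therefore $\gamma_k/k=1-r(k/n)/r(1/n)$ is a concave function of the real variable $k\in[1,n/2]$, and it vanishes at $k=1$. This gives the first assertion. It also reduces the second to the cases $k=n/2$ and $k=2$.

We use the values
$$\psi(1/12)=0.15331\ldots,\quad\psi(1/6)=0.24985\ldots,\quad\psi(1/2)=0.39894\ldots,\quad q(1/6)=0.9674\ldots.$$
For $n\ge12$ and $k=n/2$ they give $\gamma_k/k>0.56>6/11\ge k/(n-1)$.

For $k=2$, put $\kappa=1/n$. Since $\psi''=-1/\psi$,
$$(n-1)\gamma_2=(1-\kappa)\frac{2\psi(\kappa)-\psi(2\kappa)}{\kappa\psi(\kappa)}=(1-\kappa)\int_0^2\frac{(1-|v-1|)\,\kappa}{\psi(\kappa)\psi(v\kappa)}\,dv.$$
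The function $2u\psi'(u)-\psi(u)$ has the decreasing derivative $q(u)-2/r(u)$. It tends to $0$ at $0$ and is positive at $1/6$, so it is positive in between. Thus $\sqrt u/\psi(u)$ decreases on $(0,1/6]$, and $(n-1)\gamma_2$ increases with $n$ for $n\ge12$. At $n=12$ its value is $4.07\ldots>4$. ∎

## 2. Choosing representatives

**Lemma 2.** *If $c_0$ is large enough, then for every generator $z$ the pair $(z,g_{w(z)})$ has type $\ell$ for some balanced tree $\ell$ with integer values.*

*Proof.* Put $g=g_{w(z)}$. For each integer $s\ge1$, form the graph which joins $i$ and $j$ when $\delta(gz_i,gz_j)<e^{-s}$. Let $\ell_C$ be the number of $s$ for which $C$ is a component of this graph. This defines a tree with $\ell_{\bar C}=\ell_C$ and
$$e^{-u_{ij}-1}\le\delta(gz_i,gz_j)\le ne^{-u_{ij}}.$$

Suppose that the graph for $s$ has a component $C$ with $|C|>n/2$. Then $\bar C=C$, so the points $gz_i$ with $i\in C$ lie within $O(e^{-s})$ of a real point. After a rotation this point is $0$. Composing $g$ with $\operatorname{diag}(e^{s/2},e^{-s/2})$ now multiplies the $i$th factor of $\mathcal H_g(z)$ by $O(e^{-s/2})$ if $i\in C$, and by at most $e^{s/2}$ otherwise. As $\mathcal H_g(z)$ is minimal, $s$ is bounded in terms of $n$. So setting $\ell_C=0$ for $|C|>n/2$ changes each $u_{ij}$ by a bounded amount. ∎

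Any $n$ points of $\mathbb P^1(\mathbb C)$ are moved into a disc $|\xi|\ll1$ by one of $n+1$ fixed rotations. Rotations change neither $\mathcal H_g$ nor chordal distances, so we may always assume that $|gz_i|\ll1$.

**Lemma 3.** *For each $P\ge1$ there is a set of $O(\log2P)$ elements of $G$ with the following property. Every class in $\mathcal S(P,\ell)$ contains a $z$ which, for some $g$ in this set, satisfies*
$$P_g(z)\ll P,\qquad|gz_i|\ll1,\qquad|gz_i-gz_j|\ll e^{-u_{ij}}.\tag7$$

*Proof.* Let $(z,g)$ have type $\ell$, with $P_g(z)\le P$. After changing $z$ within its class we may suppose that $g=g_w$ with $w\in\mathcal D$. Each factor of $\mathcal H_g(z)$ is at least $y^{1/2}$, so $y\le P$. Hence $g$ is a bounded matrix times $\operatorname{diag}(2^{-j},2^j)$, with $0\le j\ll\log2P$. Removing the bounded matrix changes heights and chordal distances by bounded factors. Finally we apply one of the $n+1$ rotations. ∎

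In particular $N(P,\ell)\ll1$ when $P$ is bounded. In the counting lemmas below we may therefore assume that $P$ is large.

## 3. Bounds for clusters of conjugates

We use an interpolation determinant whose nonvanishing comes from Dyson's lemma. Corvaja [C] proved Roth's theorem in this way, and Maculan [M] gave a related invariant-theoretic proof with slowly moving targets. In our setting there is no distinguished approximating point. All $n$ conjugates move at the same rate, and they receive equal weight.

We start with the analytic estimate. Let $d_1,\dots,d_t$ be positive integers and let $h_1,\dots,h_t>0$. Let $\mathcal K$ be the set of integer vectors $\mathbf k$ with $0\le k_j\le d_j$, and put $M=|\mathcal K|$. The *weight* of $\mathbf k$ is $|\mathbf k|=\sum h_jk_j$, and $W(m)$ is the sum of the $m$ smallest weights in $\mathcal K$.

**Lemma 4.** *Let $\ell$ be a tree and $c\ge1$. Let $\boldsymbol\xi_1,\dots,\boldsymbol\xi_n\in\mathbb C^t$ satisfy*
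$$|\xi_{ij}|\le c,\qquad|\xi_{ij}-\xi_{i'j}|\le c\exp(-h_ju_{ii'}).$$
*Let $J_1,\dots,J_n\subseteq\mathcal K$ with $\sum|J_i|=M$. Let $\Delta$ be the determinant whose row $(i,\mathbf k)$, for $\mathbf k\in J_i$, lists the $\mathbf k$th Taylor coefficients at $\boldsymbol\xi_i$ of the monomials with exponents in $\mathcal K$. Then*
$$|\Delta|\le M!\,(2nc)^{M\sum d_j}\exp\Big(-\sum_C\ell_C\Theta_C\Big),$$
*where*
$$\Theta_C=W\Big(\sum_{i\in C}|J_i|\Big)-\sum_{i\in C}\sum_{\mathbf k\in J_i}|\mathbf k|.$$

*Proof.* Let $\mathcal T$ consist of the support of $\ell$ together with the singletons, and choose $i(C)\in C$ for each $C\in\mathcal T$. If $C$ is maximal in $\mathcal T$, put $b_{Cj}=\xi_{i(C)j}$. Otherwise let $C^+$ be the smallest member of $\mathcal T$ properly containing $C$, and put
$$b_{Cj}=(\xi_{i(C)j}-\xi_{i(C^+)j})\exp\Big(h_j\sum_{B\supsetneq C}\ell_B\Big).$$
In both cases $|b_{Cj}|\le c$. Introduce variables $T_{Bj}$, and replace $\xi_{ij}$ in $\Delta$ by
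$$Z_{ij}=\sum_{C\ni i}b_{Cj}\prod_{B\supsetneq C}T_{Bj},$$
where $B$ and $C$ run through $\mathcal T$. We obtain a polynomial $\Delta(T)$ which takes the value $\Delta$ at $T_{Bj}=e^{-h_j\ell_B}$. The absolute values of its coefficients sum to at most $M!\,(2nc)^{M\sum d_j}$.

Fix $C$ in the support of $\ell$. For $i\in C$ we have $Z_{ij}\equiv Z_j\pmod{T_{Cj}}$, where the polynomial $Z_j$ does not depend on $i$. By Taylor's formula, row $(i,\mathbf k)$ is a combination of the rows of order $\mathbf k'\ge\mathbf k$ at the single point $(Z_1,\dots,Z_t)$, with coefficients divisible by $\prod_jT_{Cj}^{k_j'-k_j}$.

Expand $\Delta(T)$ by multilinearity in the rows with $i\in C$. A term vanishes unless its indices $\mathbf k'$ are distinct. So every monomial of $\Delta(T)$ satisfies $\sum_jh_j\deg_{T_{Cj}}\ge\Theta_C$. This holds for all $C$ at once, and the lemma follows. ∎

We need the following case of the Dyson lemma of Esnault and Viehweg [EV, Theorem 0.4].

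*Let $n\ge2$ points of $\mathbb C^t$ be given, any two of which differ in every coordinate. Let $d_1\ge\dots\ge d_t$, and let $f\ne0$ be a polynomial of degree at most $d_j$ in the $j$th variable. Suppose that at each of the points all Taylor coefficients of $f$ with $\sum k_j/d_j<\theta$ vanish. Then*
$$n\operatorname{vol}\Big\{\mathbf y\in[0,1]^t:\sum y_j\le\theta\Big\}\le\prod_{j=1}^t\Big(1+(n-2)\sum_{l>j}\frac{d_l}{d_j}\Big).$$

**Lemma 5.** *Let $\ell$ be a tree, $z$ a generator and $g\in G$. If $\delta(gz_i,gz_j)\le e^{c_0-u_{ij}}$ for all $i\ne j$, then*
$$\sum_C\gamma_{|C|}\ell_C\le(n+\varepsilon)\log P_g(z)+O(1).$$

*Proof.* Suppose there is a sequence of triples $(\ell,z,g)$ along which $\sum\gamma_{|C|}\ell_C-(n+\varepsilon)h\to\infty$, where $h=\log P_g(z)$. By (3) we have $\ell_C\ll h+1$, so $h\to\infty$. Pass to a subsequence on which $\ell/h$ converges, and shrink the limit slightly. We obtain a fixed tree $x$ with $\sum\gamma_{|C|}x_C>n$ and $\ell_C\ge hx_C$ far along the sequence. We may assume $|gz_i|\ll1$ throughout.

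Let $S_t$ be a sum of $t$ independent variables, each uniform on $[-\frac12,\frac12]$. Let $\psi_t(\kappa)$ be the integral of $S_t$ over its upper tail of probability $\kappa$. By the central limit theorem $\psi_t(\kappa)/\sqrt{t/12}\to\psi(\kappa)$, so we can fix $t$ with
$$\sum_Cx_C\big(|C|\psi_t(1/n)-\psi_t(|C|/n)\big)>n\psi_t(1/n).\tag8$$
Let $\beta>0$ be small, and choose $\theta$ so that the volume in Dyson's lemma is $1/n+\beta$. Take $t$ members $(z^{(j)},g_j)$ of the sequence, with values $h_j$ of $h$, such that $h_1$ and all the ratios $h_{j+1}/h_j$ are large in terms of $t$ and $\beta$. Put $d_j=\lfloor R/h_j\rfloor$, where $R\to\infty$, and let
$$J=\Big\{\mathbf k\in\mathcal K:\sum k_j/d_j<\theta\Big\}.$$

We now construct the determinant. Choose a matrix $U_{ij}$ of determinant 1 with algebraic integer entries, whose second column is a vector $\mathbf v_{ij}$ representing $z^{(j)}_i$ as in Section 1. Consider the forms $f$ of degree $d_j$ in the $j$th of $t$ pairs of variables $(X_j,Y_j)$. To $(i,\mathbf k)$ attach the functional
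$$f\mapsto\text{the coefficient of }\prod_jX_j^{k_j}Y_j^{d_j-k_j}\text{ in }f\circ(U_{i1},\dots,U_{it}).$$
In the monomial basis this is a row of $M$ algebraic integers.

Suppose $U_{ij}$ is multiplied on the right by a lower triangular matrix with diagonal $(\pm s^{-1},s)$. Then row $(i,\mathbf k)$ is multiplied by $\pm s^{d_j-2k_j}$, and a combination of rows $(i,\mathbf k')$ with $\mathbf k'\le\mathbf k$, $\mathbf k'\ne\mathbf k$ is added to it. The matrices $\left(\begin{smallmatrix}1&\xi\\0&1\end{smallmatrix}\right)$ give the Taylor coefficients. So by Dyson's lemma, the rows with $1\le i\le n$ and $\mathbf k\in J$ have rank $M$.

List these rows in order of increasing weight, and keep each one that is independent of its predecessors. The rows kept are indexed by sets $J_i\subseteq J$, and their determinant $\Delta$ is a nonzero algebraic integer. Because of the way they were chosen, adding combinations of earlier rows to them does not change $\Delta$. The same is true of each conjugate $\phi(\Delta)$.

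Fix $\phi$. Replacing every $\phi(U_{ij})$ by $g_j\phi(U_{ij})$ is a change of basis of determinant $\pm1$ on the columns. Now $g_j\phi(U_{ij})$ equals $\left(\begin{smallmatrix}1&\xi\\0&1\end{smallmatrix}\right)$ times a lower triangular matrix as above, with $\xi=g_j\phi(z_i^{(j)})$ and $|s|\asymp\|g_j\phi(\mathbf v_{ij})\|$. Hence
$$\log|\phi(\Delta)|=\log|\Delta_\phi|+\sum_{i,j}\sum_{\mathbf k\in J_i}(d_j-2k_j)\log\|g_j\phi(\mathbf v_{ij})\|+O\Big(M\sum d_j\Big).\tag9$$
Here $\Delta_\phi$ is a determinant as in Lemma 4, formed with the points $\xi_{ij}=g_jz^{(j)}_i$, the tree $x$, and a permutation of the sets $J_i$.

Put $\omega(\mathbf k)=\sum_jh_j(d_j/2-k_j)$. As $R\to\infty$, the distribution of $\omega/R$ on $\mathcal K$ tends to that of $S_t$, and $|J|/M\to1/n+\beta$. Since $\sum|J_i|=M$, each $J_i$ differs from $J$ in $O(\beta M)$ elements. For large $R$ it follows that
$$\sum_{\mathbf k\in J_i}\omega(\mathbf k)=MR\big(\psi_t(1/n)+O_t(\beta)\big).$$
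As $\omega(\mathbf k)+|\mathbf k|$ is constant, we get in the same way
$$\Theta_C=MR\big(|C|\psi_t(1/n)-\psi_t(|C|/n)+O_t(\beta)\big)$$
for every permutation of the $J_i$.

Take the mean of (9) over $\phi$. On the left the mean is nonnegative. By (5), the mean of the double sum is $\sum_i\sum_{\mathbf k\in J_i}\omega(\mathbf k)$. Apply Lemma 4 to each $\Delta_\phi$, divide by $MR$ and let $R\to\infty$, noting that $\log M!=o(MR)$. The result is
$$\sum_Cx_C\big(|C|\psi_t(1/n)-\psi_t(|C|/n)\big)\le n\psi_t(1/n)+O_t(\beta+1/h_1).$$
This contradicts (8) when $\beta$ and $1/h_1$ are small. ∎

For small $n$ it is better to apply Roth's theorem to cross ratios, following the approach of [E1]. We use it in the following form (see [BG, Chap. 6]). If $c\in\tilde K\setminus\{0,1\}$ has absolute logarithmic height $h(c)$, then
$$\operatorname{mean}_\phi\ \log\frac{\max(1,|\phi c|,|1-\phi c|)}{\min(1,|\phi c|,|1-\phi c|)}\le(2+\varepsilon)h(c)+O(1).$$

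Put $\nu(j)=\lfloor j^2/4\rfloor$. For $I\subseteq\{1,\dots,n\}$, let $\nu_I$ be the mean of $\sum_C\ell_C\,\nu(|C\cap I'|)$ as $I'$ runs through the Galois orbit of $I$. For $j\le4$ we have $\nu(j)=\frac23\binom j2$, except that $\nu(2)$ is larger by $\frac13$. It follows that the mean of $\nu_I$ over all sets of four indices is
$$\sum_k\mu_k\sigma_k(\ell),\qquad\text{where}\quad\mu_k=4+\frac{2(n-k)(n-k-1)}{(n-2)(n-3)}.\tag{10}$$

**Lemma 6.** *Suppose $n\ge4$ and $\mathcal S(P,\ell)$ is not empty. Then $\nu_I\le(4+\varepsilon)\log P+O(1)$ whenever $|I|=4$. If $\ell$ is balanced, then*
$$\sigma(\ell)\le\Big(\frac{8n-24}{9n-24}+\varepsilon\Big)\log P+O(1).$$

*Proof.* Let $(z,g)$ have type $\ell$, with $P_g(z)\le P$. Each of the three ways of splitting a set $I'$ of four indices into two pairs gives a sum $u_{ij}+u_{kl}$. Two of these sums have a common value $s_1$, and the third has a value $s_2\ge s_1$. Moreover $s_1+s_2=\sum_C\ell_C\,\nu(|C\cap I'|)$. Let $\bar s_1,\bar s_2$ be the means over the orbit of $I$.

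The three products $\det(\mathbf v_i,\mathbf v_j)\det(\mathbf v_k,\mathbf v_l)$ attached to $I$ are algebraic integers. Up to sign they are proportional to $1,c,1-c$, where $c\in\tilde K$ is a cross ratio. By (5), $h(c)\le2\log P-\bar s_1+O(1)$. Roth's theorem gives $\bar s_2-\bar s_1\le(2+\varepsilon)h(c)+O(1)$, and the first assertion follows. The second follows from (10), since $\mu_k\ge4+n/(2n-6)$ for $k\le n/2$. ∎

## 4. Counting in boxes

As real coordinates on $K_{\mathbb R}$ we take the real $z_i$ and the real and imaginary parts of the others. A *box with sides* $r_i$, where $r_{\bar\imath}=r_i$, is a product of intervals of the corresponding lengths.

**Lemma 7.** *Let $\ell'\le\ell$ be balanced trees, and put $r_i=\exp(-\sum_{C\ni i}\ell'_C)$. For each $g$, the points $gz$ satisfying (7) lie in $O(e^{L(\ell')})$ boxes with sides $r_i$. Further,*
$$N(P,\ell)\ll e^{L(\ell')}\Big(1+P^n\prod_ir_i\Big)\log2P.$$

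*Proof.* The points lie in a symmetric convex body $\Omega\subset K_{\mathbb R}$ given by $|\xi_i|\ll1$ and $|\xi_i-\xi_j|\ll e^{-u'_{ij}}$, where $u'_{ij}$ is formed from $\ell'$. Choose a connected graph on $\{1,\dots,n\}$ with $n-1$ edges, of which exactly $|C|-1$ lie inside each $C$ in the support of $\ell'$. The form $\xi_1$ and the forms $\xi_i-\xi_j$ along the edges have determinant $\pm1$.

As in [T, Lemma 9], we bound the volume of $\Omega$ by a constant times the largest determinant of $n$ of its points. Evaluating that determinant with these $n$ linear forms gives
$$\operatorname{vol}\Omega\ll\exp\Big(-\sum_C(|C|-1)\ell'_C\Big)=e^{L(\ell')}\prod_ir_i.$$
Since $r_i\le e^{-u'_{ij}}$, the body $\Omega$ contains a box about the origin with sides $\gg r_i$. A maximal packing by translates of this box yields the first assertion.

Now divide every side of one of our boxes into $\lceil cP(\prod r_i)^{1/n}\rceil$ equal parts, with $c$ a large constant. By (4), each small box contains at most one of the points $gz$. The second assertion follows from this and Lemma 3. ∎

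In two borderline cases we need to know that most of the small boxes are empty.

**Lemma 8.** *Let $n=6$ or $8$, and put $\theta=1/400$. If $\ell$ is balanced and $\Lambda=\sum_{|C|=n/2}\ell_C\ge3\log P$, then*
$$N(P,\ell)\ll P^{2-\theta}\log2P.$$

*Proof.* Let $\ell'_C=(2-2\theta)\Lambda^{-1}\ell_C\log P$ for $|C|=n/2$, and $\ell'_C=0$ otherwise. For each $g$, Lemma 7 gives $O(P^{2-2\theta})$ boxes, with $\prod r_i=P^{-n+n\theta}$. It suffices to show that each box contains $O(P^\theta)$ of our points. At most two sets contribute to $\Lambda$, and if there are two they are complementary. So one of them, say $C$, has $\ell_C-\ell'_C\ge\frac12\log P$.

Suppose four distinct generators satisfying (7) give points of one box. Let $c\in K$ be their cross ratio. Each of the two products of differences which define $c$ becomes integral on multiplication by the four denominator ideals. Hence the height of $c$ relative to $K$ is
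$$\ll P^{2n}\prod r_i^2=P^{2n\theta}.$$
By the discriminant inequality, distinct conjugates of $c$ differ by $\gg P^{-2n^2\theta}$.

On the other hand, let $z,z'$ be any two of the four generators, and consider the numbers $(gz_i-gz_i')/r_i$. They are bounded, and by (4) each is $\gg P^{-n\theta}$ in absolute value. Those with $i\in C$ differ from one another by $O(P^{-1/2})$. Thus $|c_i-c_j|\ll P^{4n\theta-1/2}$ for $i,j\in C$. Since $(2n^2+4n)\theta<\frac12$, the $c_i$ with $i\in C$ are all equal.

If $c$ were irrational, it would be quadratic, and the Galois group would preserve the partition into $C$ and its complement. The square of $a(z)^{n/2-1}\prod(z_i-z_j)$, taken over the pairs lying in the same half, would then be a nonzero rational integer. By (7) this gives $\Lambda\le2\log P+O(1)$, contrary to hypothesis. So $c$ is rational.

Fix three of the points in the box. All the others now lie on one curve in $K_{\mathbb R}$, whose coordinates are Möbius functions of a real parameter. This curve consists of $O(1)$ arcs on which every real coordinate is monotone. In the subdivision from the proof of Lemma 7 each side has $O(P^\theta)$ parts, so the curve meets $O(P^\theta)$ of the small boxes. ∎

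## 5. The small degree case

In this section $n\ge4$ and $\ell$ is balanced. We bound the number $N_{\mathbb Q}(P,\ell)$ of rational classes which meet $\mathcal S(P,\ell)$. As in [BEG], the passage from rational classes to classes is a local matter.

**Lemma 9.** *We have*
$$N(P,\ell)\ll P^\varepsilon\max_{e^{\sigma(\ell)}\ll P_0\le P}\ (P/P_0)^2\,N_{\mathbb Q}(P_0,\ell).$$

*Proof.* Take a rational class meeting $\mathcal S(P,\ell)$, and a member $z_0$ of it with $|D(z_0)|$ minimal. If $(z,g)$ has type $\ell$ and $z$ is in this rational class, then $gz=g_0z_0$ for some $g_0\in G$. By (3), $P_{g_0}(z_0)\le P_g(z)$. Sort the rational classes by the dyadic size $P_0$ of $P_{g_0}(z_0)$. In view of (6), it is enough to show for $s>2$ that
$$\sum t(z)^{-s}\ll_s|D(z_0)|^\varepsilon,\qquad t(z)=|D(z)/D(z_0)|^{1/(n(n-1))},$$
where the sum is over the classes in the rational class of $z_0$.

These classes are represented by the $Az_0$, where $A$ runs through the nonsingular primitive integer matrices modulo $\mathrm{GL}_2(\mathbb Z)$ on the left. At a prime $p$, the row lattice of $A$ is $\mathbb Z_p\lambda+p^e\mathbb Z_p^2$ for a primitive linear form $\lambda$. We view it as a vertex of level $e$ in the usual rooted $(p+1)$-regular tree. Then $t(Az_0)=\prod_pt_p$, where
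$$\log_pt_p=e-\frac2n\sum_i\min\big(e,\operatorname{ord}_p\lambda(\mathbf v_i)\big).$$
Here the $\mathbf v_i$ represent $z_0$, and $\operatorname{ord}_p$ has been extended to $\overline{\mathbb Q}$. By the choice of $z_0$, we have $t_p\ge1$ at every vertex.

Call a vertex of level $e$ *special* if $\operatorname{ord}_p\lambda(\mathbf v_i)>e-1$ for some $i$. There are at most $n$ special vertices of each level, and their ancestors are special. A step away from the root to a vertex which is not special multiplies $t_p$ by $p$.

If two indices $i,j$ make the same vertex special, then $\operatorname{ord}_p\det(\mathbf v_i,\mathbf v_j)>e-1$, and so $e\le e_p:=\operatorname{ord}_pD(z_0)$. Beyond level $e_p$, every step therefore multiplies $t_p$ by at least $p^{1-2/n}\ge p^{1/2}$. It follows that
$$\sum t_p^{-s}\le\Big(1+ne_p+n\sum_{j\ge1}p^{-js/2}\Big)\Big(1+2\sum_{j\ge1}p^{j(1-s)}\Big).$$
The product over all $p$ is $\ll_s\prod(1+ne_p)\ll|D(z_0)|^\varepsilon$. ∎

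We will separate rational classes by congruences, in the manner of the $p$-adic determinant method [H]. Let $p$ split completely in $\tilde K$, and fix an embedding $\tilde K\subset\mathbb Q_p$. If $p\nmid D(z)$, the $z_i$ have distinct reductions in $\mathbb P^1(\mathbb F_p)$.

Let $q$ be a product of such primes, none dividing $D(z)D(z')$. We write $z\equiv z'\pmod q$ if corresponding cross ratios of the $z_i$ and of the $z_i'$ are congruent modulo each prime power dividing $q$. It suffices to check this for the $n-3$ cross ratios which involve three fixed indices.

By Chebotarev's theorem, for $Q\ge1$ and $P$ large we can choose $\lfloor\log P\rfloor^2$ completely split primes in $[QP^\varepsilon,2QP^\varepsilon]$. For $z\in\mathcal S(P,\ell)$, only $O(\log P)$ of them divide $D(z)$. So, at the cost of dividing $\mathcal S(P,\ell)$ into $O(P^\varepsilon)$ parts, we may fix a bounded number of distinct split primes, in prescribed intervals of this kind, which divide none of the discriminants.

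For $b\ge2$ and a set $I$ of $2b$ indices, put
$$\Delta_I=\det\big(1,z_i,\dots,z_i^{b-1},\,z_i',z_iz_i',\dots,z_i^{b-1}z_i'\big)_{i\in I}.$$

**Lemma 10.** *If $z,z'\in\mathcal S(P,\ell)$ satisfy $z\equiv z'\pmod q$ and $\Delta_I\ne0$, then*
$$q^{b-1}\ll P^{b^2}e^{-\nu_I}.$$

*Proof.* Let $\mathcal I$ be the Galois orbit of $I$. Each index lies in $2b|\mathcal I|/n$ members of $\mathcal I$. Put
$$E=\big(a(z)^{b-1}a(z')\big)^{2b|\mathcal I|/n}\prod_{I'\in\mathcal I}\Delta_{I'}.$$
Up to a unit, $E$ is the product of the homogeneous determinants with entries $\alpha_i^j\beta_i^{b-1-j}\beta_i'$ and $\alpha_i^j\beta_i^{b-1-j}\alpha_i'$. So $E^2$ is a nonzero rational integer. Applying one matrix to all the $\mathbf v_i$, or to all the $\mathbf v_i'$, multiplies each homogeneous determinant by a power of the determinant of that matrix.

Let $p^e\mid q$. To compute $\operatorname{ord}_pE$ we may take $\mathbf v_i$ and $\mathbf v_i'$ to be primitive vectors in $\mathbb Z_p^2$. After applying an element of $\mathrm{GL}_2(\mathbb Z_p)$ and scaling by units, we have $\mathbf v_i'\equiv\mathbf v_i\pmod{p^e}$. Each determinant then has $b-1$ disjoint pairs of congruent columns. Hence $|E|\ge q^{(b-1)|\mathcal I|}$.

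For an upper bound, apply the elements of $G$ which exhibit the types of $z$ and $z'$. We use Lemma 4 with $t=2$, $(d_1,d_2)=(b-1,1)$ and $h_1=h_2=1$, taking $J_i=\{\mathbf 0\}$ for $i\in I'$ and $J_i$ empty otherwise. The weights are $0,1,1,2,2,\dots$, so $W(j)=\nu(j)$. This gives $|E|\ll(P^{b^2}e^{-\nu_I})^{|\mathcal I|}$. ∎

**Lemma 11.** *We have*
$$N(P,\ell)\ll P^\varepsilon\Big(P^4\exp\Big(-\sum_k\mu_k\sigma_k(\ell)\Big)\Big)^{n-3}.$$

*Proof.* Since $4(n-3)\ge2$, Lemma 9 allows us to replace $N$ by $N_{\mathbb Q}$. By (10) there is a set $I_0$ of three indices with
$$\sum_{i\notin I_0}\nu_{I_0\cup\{i\}}\ge(n-3)\sum_k\mu_k\sigma_k(\ell).$$
Fix a split prime $p\in[P^\varepsilon,2P^\varepsilon]$ as above. For $i\notin I_0$, let $c_i(z)\in\mathbb Z_p$ be the cross ratio attached to $I_0\cup\{i\}$. Let $m_i$ be the least positive integer with
$$p^{m_i}\ge P^{4+\varepsilon}\exp(-\nu_{I_0\cup\{i\}}).$$
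By Lemma 6 the right side is at least 1, so $p^{m_i}$ is at most $p$ times it. It is therefore enough to show that the residues $c_i(z)\bmod p^{m_i}$ determine the rational class of $z$.

Suppose $z$ and $z'$ have the same residues, but $c_i(z)\ne c_i(z')$ for some $i$. Choose such an $i$ with $m_i$ minimal. Then $z\equiv z'\pmod{p^{m_i}}$. For $b=2$, the determinant $\Delta_I$ vanishes only when the two cross ratios attached to $I$ agree. Lemma 10 with $I=I_0\cup\{i\}$ now contradicts the choice of $m_i$.

Hence all the cross ratios agree, and there is a unique Möbius transformation taking each $z_i$ to $z_i'$. By uniqueness it is Galois invariant, so it lies in $\mathrm{PGL}_2(\mathbb Q)$. ∎

When most clusters are pairs, larger values of $b$ do better. Put
$$\tau(\ell)=\binom n2^{-1}\sum_C\nu(|C|)\ell_C.$$

**Lemma 12.** *Let $6\le n\le11$. Let $Z$ be the largest of $1$ and the numbers $P^be^{-(2b-1)\tau(\ell)}$ with $3\le b\le n/2$. Then*
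$$N(P,\ell)\ll P^\varepsilon\big(Z^{n-1/12}+P^2e^{-2\sigma(\ell)}\big).$$

*Proof.* By Lemma 9 it suffices to show that $N_{\mathbb Q}(P,\ell)\ll P^\varepsilon Z^{n-1/12}$. Put $b_1=\lfloor n/2\rfloor$. Put $b_0=3$ if $n\le10$, and $b_0=4$ if $n=11$.

For generators $z,z'$, let $d(z,z')$ be the least degree of a rational function $f$ over $\mathbb Q$ with $f(z)=z'$. By linear algebra, $d(z,z')\le b_1$. Suppose that $d(z,z')$ and $d(z',z)$ are both less than $b_0$. The composite of the two functions has degree at most $(b_0-1)^2<n-1$ and has $n$ fixed points, so it is the identity. Then $z$ and $z'$ lie in the same rational class.

Now suppose $z,z'\in\mathcal S(P,\ell)$ and $d(z,z')=b\ge b_0$. Write $f=A/B$ in lowest terms. If we multiply row $i$ of $\Delta_I$ by $B(z_i)$, the columns become the values of the polynomials $T^jB(T)$ and $T^jA(T)$ with $j<b$. These form a basis of the polynomials of degree less than $2b$. So $\Delta_I\ne0$ for every set $I$ of $2b$ indices.

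Since $\nu(j)/\binom j2$ is nonincreasing, the mean of $\nu_I$ over these sets is at least $\binom{2b}2\tau(\ell)$. By Lemma 10, a congruence $z\equiv z'\pmod q$ therefore forces
$$q\ll Z^{b/(b-1)}.\tag{11}$$

Fix distinct split primes
$$p_{b_1}\asymp Z^{b_1/(b_1-1)}P^\varepsilon,\qquad p_b\asymp Z^{1/(b(b-1))}P^\varepsilon\quad(b_0\le b<b_1).$$
Then $p_b\cdots p_{b_1}\gg Z^{b/(b-1)}P^\varepsilon$. By (11), generators congruent modulo this product have $d(z,z')<b$ and $d(z',z)<b$. We divide our generators into congruence classes modulo $p_{b_1}$, subdivide these modulo $p_{b_1-1}$, and continue down to $p_{b_0}$. Each final part lies in one rational class. The first step produces at most $p_{b_1}^{n-3}$ parts.

Consider a later step, with the prime $p=p_b$, and fix $z$ in the part to be subdivided. Every $z'$ in this part equals $A(z)/B(z)$, where $A$ and $B$ are integral binary forms of a common degree at most $b$, not both zero modulo $p$. Suppose their reductions have a greatest common divisor of degree $r$. Then, apart from at most $r$ indices, the reduction of $z_i'$ is the image of that of $z_i$ under a single map of degree at most $b-r$.

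The points of $\mathbb P^1(\mathbb F_p)^n$ with this property for some $r\le b$ number
$$\ll\sum_{r\le b}p^{2(b-r)+1+r}\ll p^{2b+1}.$$
They form a set stable under $\mathrm{PGL}_2(\mathbb F_p)$, which acts freely on points with distinct coordinates. So our part splits into $O(p^{2b-2})$ congruence classes.

In all there are $\ll P^{O(\varepsilon)}Z^{E_n}$ parts, where
$$E_n=\frac{(n-3)b_1}{b_1-1}+\sum_{b_0\le b<b_1}\frac2b.$$
For $n=6,7,\dots,11$ the values of $E_n$ are $\frac92,\ 6,\ \frac{22}3,\ \frac{26}3,\ \frac{119}{12},\ \frac{21}2$. Each is at most $n-\frac1{12}$. ∎

## 6. Estimating forms with deep clusters

*Proof of the proposition.* For $n=3$ the only balanced tree is zero, so let $n\ge4$. Suppose the proposition fails for some $\beta$. By (6) we have $\ell_C\ll\log2P$ whenever $N(P,\ell)\ne0$. So there is a sequence of pairs $(P,\ell)$ with $P\to\infty$, along which $\ell/\log P$ tends to a balanced tree $x\ne0$ and
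$$N(P,\ell)\ge P^{n(1-\sigma)-o(1)}.\tag{12}$$
Here and below, $\sigma$, $\sigma_k$ and $\tau$ refer to $x$. We also put $x_k=\sum_{|C|=k}x_C$. By Lemma 6, $\sigma<1$.

Let $0\le x_k'\le x_k$ with $\sum kx_k'\le n$. Apply Lemma 7 with $\ell'_C=(x'_k/x_k)\ell_C$ for $|C|=k$, taking $\ell'_C=0$ if $x_k=0$. Comparison with (12) gives
$$\sum_k(k-1)x_k'\le n\sigma=\sum_k\frac{k(k-1)}{n-1}x_k.\tag{13}$$

If $n\ge12$, Lemma 5 allows the choice $x'_k=\gamma_kx_k/k$, and then (13) contradicts Lemma 1.

From now on let $n\le11$. The choice $x'=x$ would contradict (13), so $\sum kx_k>n$. Define $m\ge2$ by
$$\sum_{k>m}kx_k\le n<\sum_{k\ge m}kx_k.$$
Take $x_k'=x_k$ for $k>m$ and $x_k'=0$ for $k<m$, and choose $x_m'$ so that $\sum kx_k'=n$. Then (13) becomes
$$\sigma-\frac1n\sum_{k>m}\Big(\frac km-1\Big)x_k\ge1-\frac1m.\tag{14}$$
From Lemma 11 and (12) we also have
$$(n-3)\Big(4-\sum_k\mu_k\sigma_k\Big)\ge n(1-\sigma).\tag{15}$$

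If $n=4$ or $5$, only $k=2$ occurs. Then (14) says that $\sigma\ge\frac12$, while (15) gives $\sigma\le\frac37$. So we may assume $6\le n\le11$.

Suppose first that $m=2$. For $k=2,3,4,5$ the number $\binom k2-\nu(k)$ equals $0,1,2,4$. When $k\le n/2$, this is at most $(k-2)(n-1)/5$. Hence (14) gives
$$\sigma-\tfrac12\ge\tfrac54(\sigma-\tau)\ge0.$$
It follows that $\tau\ge\frac12$, and that for $b\ge3$
$$b-(2b-1)\tau\le3-5\tau\le1-\sigma.$$
Thus $Z\le P^{1-\sigma+o(1)}$ in Lemma 12, and that lemma contradicts (12).

Now suppose that $m\ge3$. Multiply (14) by $m/(m-1)$, and use $x_k\ge n\sigma_k/(k-1)$ for $k>m$. The coefficient of $\sigma_k$ is then $m/(m-1)$ for $k\le m$ and $k/(k-1)$ for $k>m$. Therefore
$$\frac32\sigma_2+\sum_{k\ge3}\frac k{k-1}\sigma_k\ge1.$$
On the other hand, (15) can be written as
$$\sum_kf_k\sigma_k\le1,\qquad f_k=1+\frac{2(n-k)(n-k-1)}{3(n-2)(n-4)}.$$
For $k\le n/2$ one checks that
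$$f_2>\tfrac32,\qquad f_3\ge\tfrac32,\qquad f_4\ge\tfrac43,\qquad f_5>\tfrac54,$$
with equality only for $(n,k)=(6,3)$ and $(8,4)$. We conclude that $n=6$ or $8$ and that $\sigma=\sigma_{n/2}=1-2/n$. Then $x_{n/2}=4-4/n>3$ and $n(1-\sigma)=2$, so Lemma 8 contradicts (12). ∎

## 7. Forms with well separated roots

For $R\ge1$, let $\mathcal F_R$ be the set of $\mathbf z\in\mathcal F$ with $|z_i|\le R$ and $|z_i-z_j|\ge1/R$ for all $i\ne j$. Let $V_R$ be the part of the integral $V$ which comes from $\mathcal F_R$, and put
$$c^*=\frac{\rho_K}{2\zeta_K(2)|D_K|^{1/2}}.$$

**Lemma 13.** *Let $T=X^{1/(2n-2)}\ge1$. The number of generators $z\in\mathcal F_R$ with $|D(z)|\le X$ is*
$$c^*V_RT^2+O\big(R^{2n}T^{2-1/(2n)}\big).$$
*The number of these with $w(z)$ on the boundary of $\mathcal D$ is bounded by the error term.*

*Proof.* Put $f(\mathbf z)=\prod_{i<j}|z_i-z_j|^{-1/(n-1)}$, so that $f\le R^{n/2}$ on $\mathcal F_R$. Every element of $K\cap\mathcal F_R$ is a generator, and $|D(z)|\le X$ means that $a(z)\le Tf(z)$. For an ideal $\mathfrak q$ let
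$$B_{\mathfrak q}=\{\mathbf z\in\mathcal F_R:Tf(\mathbf z)\ge N\mathfrak q\}.$$
These sets lie in one semialgebraic family.

For ideals $\mathfrak d$, the lattices $(N\mathfrak d)^{1/n}\mathfrak d^{-1}$ have covolume $|D_K|^{1/2}$ and no nonzero vector shorter than 1. They therefore lie in a compact set of lattices. Davenport's lemma ([D1]; see [BW] for semialgebraic families) gives
$$|\mathfrak d^{-1}\cap B_{\mathfrak q}|=|D_K|^{-1/2}N\mathfrak d\,\operatorname{vol}B_{\mathfrak q}+O\big(R^{n-1}(N\mathfrak d)^{1-1/n}\big).$$
By Möbius inversion, the number of $z\in B_{\mathfrak q}$ with denominator ideal $\mathfrak q$ is
$$|D_K|^{-1/2}\varphi(\mathfrak q)\operatorname{vol}B_{\mathfrak q}+O\big(R^{n-1}(N\mathfrak q)^{1-1/(2n)}\big),$$
where $\varphi$ is Euler's function for $K$.

Sum this over $N\mathfrak q\le TR^{n/2}$. The classical count $\rho_Kt+O(t^{1-1/n})$ of ideals of norm at most $t$ gives
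$$\sum_{N\mathfrak q\le t}\varphi(\mathfrak q)=\frac{\rho_K}{2\zeta_K(2)}t^2+O(t^{2-1/n})\qquad(t>0).$$
Taking $t=Tf(\mathbf z)$ and integrating over $\mathcal F_R$ proves the first assertion. The second follows in the same way, since the preimage of the boundary of $\mathcal D$ is a semialgebraic set of measure zero. ∎

**Lemma 14.** *For $H\ge1$, the number of generators $z\in\mathcal F$ with $\mathcal H_{g_{w(z)}}(z)\le H$ and $\max_i|z_i|>R$ is $O(H^{2+\varepsilon}/R)$.*

*Proof.* Let $y$ and $Z_i$ be the powers of 2 with
$$y\le\operatorname{Im}w(z)<2y,\qquad Z_i\le\max(y,|z_i|)<2Z_i.$$
The height in question is $\asymp a(z)y^{-n/2}\prod Z_i$. So there are $O(H^\varepsilon)$ possibilities for $y,Z_1,\dots,Z_n$. For each of them we have $a(z)\le A$, where $1\le A\ll Hy^{n/2}/\prod Z_i$.

Consider the numbers $z+k$ for integers $0\le k\le y$. Distinct pairs $(z,k)$ give distinct numbers, because $w(z+k)=w(z)+k$. They all have $a(z+k)\le A$ and lie in a box with sides $O(Z_i)$. By (4), such a box contains $O(A^2\prod Z_i)$ of them. The number of $z$ is therefore
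$$\ll H^2y^{n-1}\Big/\prod Z_i\ll H^2/R.\qquad∎$$

## 8. Proofs of the theorems

*Proof of Theorem 1.* Let $N^*(X)$ be the number of generators $z\in\mathcal F$ with $|D(z)|\le X$. Each class has $O(1)$ members in $\mathcal F$. Put $\theta=1/(32n^3)$ and $\beta=\theta/(4n)$. Let $X$ be large, and let $X^\theta\le R\le X^{2\theta}$.

To each $z$ counted by $N^*(X)$ attach the tree $\ell$ of Lemma 2. By (6), $z\in\mathcal S(P,\ell)$ with $P\asymp X^{1/(n(n-1))}e^{\sigma(\ell)}$. By Lemma 6 (trivially if $n=3$) we have $\log P\ll\log X$, so only $O(X^\varepsilon)$ trees occur. The proposition shows that the trees with $L(\ell)>\beta\log X$ contribute $O(X^{1/(n-1)-\eta})$ for some $\eta>0$.

If $L(\ell)\le\beta\log X$, then $|z_i-z_j|\gg X^{-\beta}$, so $|z_i-z_j|\ge1/R$. In this case we also have
$$\mathcal H_{g_{w(z)}}(z)^2\ll X^{1/(n-1)+n\beta}.$$
By Lemma 14, only $O(X^{1/(n-1)-\theta/2})$ of these $z$ lie outside $\mathcal F_R$. Lemma 13 now gives, after decreasing $\eta$,
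$$N^*(X)=c^*V_RX^{1/(n-1)}+O\big(X^{1/(n-1)-\eta}\big).\tag{16}$$
The $z$ with $w(z)$ on the boundary of $\mathcal D$ fall within the error term.

Comparing (16) for $R=X^\theta$ and $R=X^{2\theta}$, we find that $V_{R^2}-V_R\ll R^{-\eta/\theta}$ for all large $R$. Summing this over $R,R^2,R^4,\dots$ shows that $V$ is finite and that $V-V_R\ll R^{-\eta/\theta}$. So (16) holds with $V$ in place of $V_R$.

The equivalence classes of primitive forms belonging to $K$ correspond to the orbits of $\mathrm{PGL}_2(\mathbb Z)\times\mathrm{Aut}\,K$ on the generators. Automorphisms do not change $w(z)$. If $w(z)$ is interior to $\mathcal D$, the orbit of $z$ therefore meets $\mathcal F$ in exactly $|\mathrm{Aut}\,K|$ points. Thus the number of primitive classes satisfying (1) is
$$\frac{c^*V}{|\mathrm{Aut}\,K|}X^{1/(n-1)}+O\big(X^{1/(n-1)-\eta}\big).$$
Since $D(cF)=c^{2n-2}D(F)$, summing over the content $c$ multiplies the main term by $\zeta(2)$. The error terms form a convergent series if $\eta<1/(2n-2)$, as we may assume.

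It remains to evaluate $V$ when $K$ is totally real. Let $t_4,\dots,t_n$ be the images of $z_4,\dots,z_n$ under the Möbius map taking $z_1,z_2,z_3$ to $0,1,\infty$. Our measure is the product
$$\frac{dz_1\,dz_2\,dz_3}{|(z_1-z_2)(z_1-z_3)(z_2-z_3)|}\times\Big|\prod_it_i(1-t_i)\prod_{i<j}(t_i-t_j)\Big|^{-2/(n-1)}d\mathbf t.$$
The first factor is a Haar measure on $\mathrm{PGL}_2(\mathbb R)$. On each component it is half the Liouville measure of the unit tangent bundle of the hyperbolic plane, so $\mathrm{PGL}_2(\mathbb Z)$ has covolume $\pi^2/3=2\zeta(2)$.

By symmetry, the second factor gives equal mass to each of the $(n-1)!/2$ chambers in $\mathbb R^{n-3}$. Of these, $(n-3)!$ fill the unit cube. By Selberg's integral [Se] and the multiplication formula for $\Gamma$, the mass of the cube is
$$\Gamma\Big(\frac{n-2}{n-1}\Big)^{3-n}\prod_{j=1}^{n-3}\Gamma\Big(\frac j{n-1}\Big)^2=\frac{(2\pi)^{n-2}}{n-1}\,\Gamma\Big(\frac{n-2}{n-1}\Big)^{1-n}.$$
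Multiplying by $2\zeta(2)\cdot(n-1)(n-2)/2$ gives the stated value. ∎

*Proof of Theorem 2.* Define $e_n$ by
$$1-\frac1{e_n}=\min\left\{\frac{8n-24}{9n-24},\ \ \frac{n-2}{2n-2}\Big(1-\frac{r(1/2)}{r(1/n)}\Big)^{-1}\right\}.$$
Since $r(1/n)\sim\sqrt{2\log n}$, the numbers $e_n$ have the required size.

We may assume that $F$ is primitive, and pass to an equivalent form $F_z$ with $z\in\mathcal F$. Put $g=g_{w(z)}$ and $P=P_g(z)$, and let $\ell$ be the tree of Lemma 2. Lemmas 1, 5 and 6 give
$$\sigma(\ell)\le(1-1/e_n+\varepsilon)\log P+O(1).$$
By (6), after renaming $\varepsilon$, we get $P^n\ll|D(z)|^{e_n/(n-1)+\varepsilon}$.

Write $w(z)=x+y\sqrt{-1}$. Then $1+|z_i|^2\ll|z_i-x|^2+y^2$ and $y\le P$. Hence
$$H(F_z)\ll y^{n/2}\mathcal H_g(z)\le P^n,$$
which proves the upper bound.

For the last assertion, suppose $K$ has $s\le1$ real embeddings and $r$ pairs of complex ones. Let $T$ be large. Consider the point of $K_{\mathbb R}$ whose nonreal coordinates are $\pm T\sqrt{-1}$ and whose real coordinate, if there is one, is $0$. The integers of $K$ form a lattice, and those which do not generate $K$ lie in finitely many proper subspaces. So there is an integral generator $z$ within a bounded distance of this point. It satisfies
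$$|D(z)|\ll T^{2r(r+2s)}.$$

Let $U\in\mathrm{GL}_2(\mathbb Z)$ have rows $\mathbf u_1,\mathbf u_2$. Then $H(F_z\circ U)\gg\prod_i\|\mathbf u_1-z_i\mathbf u_2\|$. Each nonreal factor is $\gg T\|\mathbf u_2\|$, and a real factor is at least $1/\|\mathbf u_2\|$. So every form equivalent to $F_z$ has height $\gg T^{2r}$. Letting $T\to\infty$, we see that an admissible exponent is at least $1/(r+2s)\ge2/(n+3)$. ∎

*Proof of Theorem 3.* Put $\ell_C=0$ for $C\notin\mathcal T$. Since $\delta(z_i,z_j)\le\min(1,|z_i-z_j|)$, Lemma 5 applies with $g=1$. The theorem follows because
$$n\log P_1(z)=2\log\mathcal H_1(z)\le2\log H(F)+O(1).\qquad∎$$
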